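\documentclass[10pt]{amsart}

\usepackage{amsmath, amssymb}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\muhyp}{\mu_{\mathrm{hyp}}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Heights of the Hecke components of Gross--Schoen cycles on modular curves $X_0(N)$}
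\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We estimate the Beilinson--Bloch heights of the Hecke components of the Gross--Schoen cycle on $X_0(N)^3$. When one newform is fixed, these heights satisfy a large sieve inequality of the strength predicted by the Lindel\"of hypothesis. At prime level $p$ we find an asymptotic expression for their sum and show that it is positive for every newform, as the arithmetic Hodge index conjecture predicts. It follows that cycles defined over $\qq$ span a subgroup of rank $\gg p^2$ in the Griffiths group of $X_0(p)^3$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this article we split the Arakelov self-intersection number of a modular curve under the Hecke algebra and estimate the pieces one newform at a time. Let $g$ be the genus of $X_0(N)$. The self-intersection of the relative dualizing sheaf is asymptotic to $3g\log N$. This is due to Abbes--Ullmo \cite{AU} and Michel--Ullmo \cite{MU} for square-free $N$ prime to $6$, and to Banerjee--Borah--Chaudhuri \cite{BBC} for $N=p^2$. Further levels and related invariants are treated in \cite{DoM, LG}.

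By a theorem of Zhang \cite{Z10}, this number is essentially the height of the Gross--Schoen cycle of the curve, up to local terms. For a modular curve the cycle breaks into components indexed by triples of newforms, and the central conjectures concern these components. Their heights should be non-negative, by Beilinson's Hodge index conjecture \cite{Bei}, and should be central derivatives of triple product $L$-functions, by the conjecture of Gross and Kudla \cite{GK}. The asymptotic formulas above control only the sum of about $g^3$ such heights. Since the signs are unknown, they do not bound a single term.

Our first result is an upper bound. Let $X=X_0(N)$, let $\Delta$ be the modified diagonal cycle on $X^3$ with base point the cusp $\infty$ \cite{GS}, and let $\langle\ ,\ \rangle$ be the Beilinson--Bloch height pairing. Let $\cB_N$ be the set of newforms of weight two for $\Gamma_0(N)$ without complex multiplication. For $f,h,k\in\cB_N$, let $\Delta_{f,h,k}\in \mathrm{CH}^2(X^3)\otimes\rr$ be the corresponding component of $\Delta$, and put
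\[
Q(f,h,k)=\langle \Delta,\Delta_{f,h,k}\rangle=\langle \Delta_{f,h,k},\Delta_{f,h,k}\rangle .
\]
Write $\psi(N)=[\SL_2(\zz):\Gamma_0(N)]$.

\begin{theorem}\label{sieve}
For every $N$, every $f\in\cB_N$ and all complex numbers $a_h,b_k$, we have
\[
\Big|\sum_{h,k\in\cB_N}a_hb_k\,Q(f,h,k)\Big|\ll \frac{\log N}{\psi(N)}\Big(\sum_h|a_h|^2\Big)^{1/2}\Big(\sum_k|b_k|^2\Big)^{1/2},
\]
with an absolute implied constant. In particular $|Q(f,h,k)|\ll \log N/\psi(N)$ for every triple.
\end{theorem}

To measure this bound, take $N=p$ prime and a triple with root number $-1$. The Gross--Kudla conjecture gives $L'(\frac12,f\times h\times k)=p^{2+o(1)}Q(f,h,k)$. The Lindel\"of hypothesis would then yield Theorem~\ref{sieve} with $p^{\epsilon}$ in place of $\log p$. Conversely, under the Gross--Kudla conjecture, Theorem~\ref{sieve} gives $L'(\frac12,f\times h\times k)\ll p^{1+\epsilon}$ with all three forms varying, where the convexity bound is $p^{5/4+\epsilon}$.

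The second result is the analogue of the formula $3g\log N$ for a single newform. It also shows that Theorem~\ref{sieve} is sharp at prime level, including the logarithm.

\begin{theorem}\label{asymp}
As the prime $p$ tends to infinity, uniformly for all newforms $f$ of weight two and level $p$,
\[
\sum_{h,k\in\cB_p}Q(f,h,k)=\frac52\log p+2\,\frac{L'}{L}(1,\Sym^2f)+o(\log p).
\]
Moreover the left hand side is at least $(\frac76-o(1))\log p$. Thus, for large $p$, the $f$-isotypic part of $\Delta$ in the first variable has positive height for every $f$.
\end{theorem}

\begin{corollary}\label{rank}
There is $c>0$ such that, for all large primes $p$, at least $cp^2$ triples of pairwise distinct newforms of level $p$ have $Q(f,h,k)>0$. The Hecke translates of $\Delta$ span a subgroup of rank at least $cp^2$ modulo algebraic equivalence over $\overline{\qq}$.
\end{corollary}

These results fall short of the two conjectures. We do not determine the sign of a given $Q(f,h,k)$ with three distinct forms, and we do not prove the Gross--Kudla formula. The statement on $L$-functions above is therefore conditional. The numbered statements are unconditional.

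The main difficulty is that the projector onto a newform is an irrational correspondence with no useful bound on its denominators. We use only that it is a limit of polarizations and has rank one. It then defines a nef class $\Theta_f$ on $X$ with self-intersection exactly zero. The $j$-invariant gives a second such class, and the Manin--Drinfeld theorem reduces their pairing to a Rankin--Selberg integral. Hence all the $\Theta_f$ are close to one another. The Hodge index theorem on $X^2$, for two degenerate polarizations attached to $f$, converts this into Theorem~\ref{sieve}.

Several ingredients come from earlier work. The expression of $Q$ as an intersection number on $X^2$ is Zhang's \cite{Z10}. Nef classes and the Hodge index theorem on self-products were used by de Jong \cite{dJ} and Wilms \cite{Wi} to bound the admissible self-intersection from below. The pairing of two classes of height zero is the Arakelov--Zhang pairing \cite{PST}, whose triangle inequality was observed by Fili \cite{Fi}; DeMarco and Mavraki \cite{DM} used it with real coefficients. The non-vanishing of $\Delta$ for many modular curves was proved in \cite{KLQY} with Chow--Heegner points, which detect components with a repeated form. Gao and Zhang \cite{GZ} proved positivity of the total height for curves of large height in an open subset of the moduli space.

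\section{Adelic intersection pairing}\label{sec:prelim}

\subsection{Real classes}
Let $Y$ be a projective variety of dimension $n$ over $\qq$. A \emph{class} on $Y$ is a real linear combination of integrable adelic line bundles in the sense of Zhang \cite{Z95}. We write $[M]$ for the underlying real line bundle of a class $M$. Any $n+1$ classes have an intersection number. If $F$ is the class of arithmetic degree one pulled back from $\operatorname{Spec}\zz$, then $F\cdot M_1\cdots M_n=[M_1]\cdots[M_n]$.

At each place $v$ there is a measure $c_1(M_1)\cdots c_1(M_n)$ on the analytification of $Y$ over $\cc_v$, of total mass $[M_1]\cdots[M_n]$. If $M_0$ is an integrable adelic line bundle with a non-zero section $s$, then by \cite{CT}
\begin{equation}\label{induction}
M_0\cdots M_n=(M_1\cdots M_n)|_{\Div s}-\sum_v\int\log\|s\|_v\;c_1(M_1)\cdots c_1(M_n).
\end{equation}
We call a class \emph{nef} if it is a limit of nef rational classes inside a finite dimensional space of classes. Intersection numbers and measures of nef classes are non-negative.

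We need the following case of the Hodge index theorem of Yuan and Zhang \cite[Theorem 1.3]{YZ}. If $Y$ is a smooth geometrically connected surface, $M$ is nef and $[M]^2>0$, then
\begin{equation}\label{hodge2}
[D]\cdot[M]=0\quad\Longrightarrow\quad D^2\cdot M\le0 .
\end{equation}
It is stated there for rational classes. For real classes, choose rational $D_i\to D$ and nef rational $M_i\to M$, and apply it to $D_i-\frac{[D_i][M_i]}{[M_i]^2}M_i$.

On an abelian variety, a class is \emph{canonical} if it is a real combination of symmetric rigidified line bundles with their canonical metrics. Ample canonical classes are nef.

\begin{lemma}\label{zero}
Let $A$ be an abelian variety over $\qq$, and let $M$ be a nef canonical class such that $[M]^2=0$ in $H^4(A(\cc),\rr)$. Let $H$ be an ample symmetric line bundle with its canonical metric. Then $(M^2\cdot H^{n-1})|_Y=0$ for every subvariety $Y\subset A$ of dimension $n\ge1$.
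\end{lemma}

\begin{proof}
We use descending induction on $n$. If $Y=A$, pulling back by multiplication by $2$ multiplies the number both by $4^{n+1}$ and by $4^n$, so it vanishes.

Suppose the statement holds for $Y$ of dimension $n\ge2$, and let $Y'\subset Y$ have codimension one. Choose a non-zero section $s$ of a multiple of $H|_Y$ which vanishes on $Y'$. The measures $c_1(M)^2c_1(H)^{n-2}$ on $Y$ are non-negative and have total mass zero, so they vanish. By \eqref{induction}, $(M^2\cdot H^{n-2})|_{\Div s}=0$. Every component of $\Div s$ contributes a non-negative amount, so $Y'$ contributes zero.
\end{proof}

\subsection{Classes on the modular curve}
From now on $X=X_0(N)$ has genus $g\ge2$, which excludes finitely many $N$. Let $J$ be its Jacobian. We normalize the N\'eron--Tate pairing $(\ ,\ )$ so that $(z,z)=-z^2$ for the flat metric on $z\in J(\qq)$.

We recall the admissible pairing \cite{Z93}. Let $\mu_v$ be the admissible probability measure. It is the canonical volume form if $v=\infty$, and is supported on the reduction graph of the stable model otherwise. Let $\cD$ be the class of the diagonal of $X^2$ with its admissible metric, and let $G_v=-\log\|1\|_v$ be its Green's function, normalized by $\int G_v(x,y)\,d\mu_v(y)=0$. Let $\omega_a$ and $e$ be the admissible classes of the canonical divisor and of the cusp $\infty$, and put $\xi=\omega_a/(2g-2)$. Both $e$ and $\xi$ have curvature $\mu_v$, and $\cD$ restricts to $-\omega_a$ on the diagonal.

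For a complex measure $\rho$ of total mass zero, put
\[
\cE_v(\rho)=\iint G_v(x,y)\,d\rho(x)\,d\overline{\rho}(y)\ge0 .
\]
A class $D$ of degree zero on $X$ is the sum of a flat class and a vertical one. The Faltings--Hriljac formula therefore reads
\begin{equation}\label{hodge1}
\|D\|^2:=-D^2=([D],[D])+\sum_v\cE_v(c_1(D)_v).
\end{equation}
In particular $\|\cdot\|$ is a seminorm.

Let $\TT\subset\operatorname{End}(J)\otimes\qq$ be generated by the Hecke operators prime to $N$. Each $T\in\TT\otimes\rr$ is self-adjoint, and defines a canonical class $L_T$ on $J$ with height function $\frac12(Tz,z)$. This class is nef when $T$ is positive semidefinite. Let $\iota(x)=x-\infty$ and $\Theta_T=\iota^*L_T$. Let $p_1,p_2$ be the projections of $X^2$. By the parallelogram law there is a class $t_T$ on $X^2$ such that
\begin{equation}\label{parallel}
p_1^*\Theta_T+p_2^*\Theta_T\pm t_T=(\iota p_1\mp\iota p_2)^*L_T .
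\end{equation}
It is the correspondence $T$, rigidified along $\infty$, with the metric coming from the Poincar\'e bundle. It restricts to $-2\Theta_T$ on the diagonal, and to the flat class $T\iota(x)$ on $\{x\}\times X$. For $T=1$ we have
\begin{equation}\label{t1}
t_1=\cD-p_1^*e-p_2^*e+(e^2)F,\qquad 2\Theta_1=\omega_a+2e-(e^2)F .
\end{equation}

The Deligne pairing of two flat classes is minus the Poincar\'e bundle; the metrics agree since both are biadditive. Put $b(M)=[M]-(\deg M)\infty$ for a class $M$ on $X$. Pushing forward along a projection, we get
\begin{equation}\label{rules}
p_i^*M\cdot t_S\cdot t_T=-2\,M\cdot\Theta_{ST},\qquad p_1^*M\cdot p_2^*M'\cdot t_T=-(Tb(M),b(M')).
\end{equation}

A newform $f$ defines an idempotent $\pi_f\in\TT\otimes\rr$, of rank one on holomorphic differentials. We write $L_f,\Theta_f,t_f$ for the classes attached to $\pi_f$. By definition $\Delta_{f,h,k}=([t_f]\otimes [t_h]\otimes [t_k])\Delta$. Zhang's formula \cite[Theorem 2.3.5]{Z10} states that $\langle\Delta,([t_R]\otimes[t_S]\otimes[t_T])\Delta\rangle=t_R\cdot t_S\cdot t_T$ for any three such correspondences. Hence
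\begin{equation}\label{zhang}
Q(f,h,k)=t_f\cdot t_h\cdot t_k .
\end{equation}

We scale newforms so that $\int_X|f|^2\,dx\,dy=1$. The class $\Theta_f$ is nef of degree one. Its curvature $\mu_{f,v}$ is a probability measure, and $\mu_{f,\infty}=|f|^2dx\,dy$. The point $b_f=b(\Theta_f)\in J(\qq)\otimes\rr$ is, up to a scalar, the Chow--Heegner point of \cite{DRS}. The curvature form of $L_f$ has rank one, so its square vanishes, and Lemma~\ref{zero} gives
\begin{equation}\label{square}
\Theta_f^2=0 .
\end{equation}

\section{Eisenstein series and the class of a newform}\label{sec:eis}

In this section we compare $\Theta_f$ with the height of the $j$-invariant.

\subsection{A Rankin--Selberg integral}
Let $E(z,s)=\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\zz)}\Im(\gamma z)^s$ be the Eisenstein series of level one, and put
\[
R_f(s)=\int_XE(z,s)\,d\mu_{f,\infty},\qquad I_f=\int_X\log^+|j|\;d\mu_{f,\infty}.
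\]
The function $R_f$ has residue $3/\pi$ at $s=1$. Let $Y(z)=\max_{\gamma\in\SL_2(\zz)}\Im(\gamma z)\ge\sqrt3/2$.

\begin{lemma}\label{RS}
For $f\in\cB_N$ we have $I_f\ll\int Y\,d\mu_{f,\infty}\ll\log N$. If $N=p$ is prime, then
\[
\frac16I_f=\log p+\frac{L'}{L}(1,\Sym^2f)+O(\log\log p).
\]
\end{lemma}

\begin{proof}
Put $s_0=1+1/\log N$ and $L(s)=L(s,\Sym^2f)$. We first show that
\begin{equation}\label{logder}
\frac{L'}{L}(s)\ll\log N\qquad(1\le s\le s_0).
\end{equation}
Since $f$ has no complex multiplication, $L(s)$ is entire and its non-trivial zeros $\rho$ satisfy $|1-\rho|\gg1/\log N$; see \cite{GHL} and \cite[Theorem 5.44]{IK}. Hence $0\le\Re\frac1{s-\rho}\ll\Re\frac1{s_0-\rho}$ in our range. The Hadamard product gives $\frac{L'}{L}(s)=\sum_\rho\Re\frac1{s-\rho}+O(\log N)$, and Deligne's bound gives $\frac{L'}{L}(s_0)\ll\log N$. This proves \eqref{logder}.

We have $\log^+|j|\ll Y\ll E(\cdot,s_0)$, so the first claim amounts to $R_f(s_0)\ll\log N$. Unfolding gives
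\[
R_f(s)=\frac{C\,A(s)}{s-1}\prod_{\ell\mid N}Z_\ell(s),\qquad
A(s)=(s-1)\frac{\Gamma(s+1)}{(4\pi)^s}\frac{\zeta^N(s)L^N(s)}{\zeta^N(2s)} .
\]
Here $C>0$ is independent of $s$, the superscript $N$ removes the Euler factors at primes dividing $N$, and
\[
Z_\ell(s)=\int_{\GL_2(\zz_\ell)}\int_{\qq_\ell^\times}\left|W_\ell\left(\left(\begin{smallmatrix}y&0\\0&1\end{smallmatrix}\right)u\right)\right|^2|y|_\ell^{s-1}\,d^\times y\,du ,
\]
where $W_\ell$ is the local Whittaker function of $f$ for an unramified additive character.

Suppose $\ell^n\,\|\,N$. The translate of $W_\ell$ by $u$ is fixed by the principal congruence subgroup of level $\ell^n$, and in particular by $\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ for $x\in\ell^n\zz_\ell$. So the integrand vanishes unless $|y|_\ell\le\ell^n$, and $Z_\ell(s_0)\le\ell^{n(s_0-1)}Z_\ell(1)$. Comparing with the residue at $s=1$, we obtain
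\[
(s_0-1)R_f(s_0)\le\frac3\pi N^{s_0-1}\frac{A(s_0)}{A(1)} .
\]
The removed Euler factors change the logarithmic derivative by $O(\sum_{\ell\mid N}\log\ell)$. By \eqref{logder} the right hand side is therefore bounded, as required.

Let $N=p$. There are two cusps, of widths $1$ and $p$, and the Atkin--Lehner involution exchanges them and preserves $\mu_{f,\infty}$. With $\lambda_f(n)$ the normalized Hecke eigenvalues, classical unfolding gives
\[
R_f(s)=C'(1+p^s)\frac{\Gamma(s+1)}{(4\pi)^s}\sum_{n\ge1}\frac{\lambda_f(n)^2}{n^s}
=C'p^s\,\frac{\Gamma(s+1)}{(4\pi)^s}\frac{\zeta(s)L(s)}{\zeta(2s)} .
\]
So the constant term of $\frac\pi3R_f(s)$ at $s=1$ is $\log p+\frac{L'}{L}(1)+O(1)$. By Kronecker's limit formula, the constant term of $\frac\pi3E(z,s)$ is
\[
-\log(y|\eta(z)|^4)+O(1)=\tfrac16\log^+|j(z)|-\log Y(z)+O(1).
\]
Finally $\int\log Y\,d\mu_{f,\infty}=O(\log\log p)$, by Jensen's inequality and the first claim.
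\end{proof}

\subsection{The pairing with the $j$-invariant}
Give $\mathcal O(1)$ on $\mathbb P^1$ the metric which defines the Weil height, and put $\theta=j^*\mathcal O(1)/\psi(N)$. This class has degree one and $\theta^2=0$. We denote its curvature by $\nu_v$.

\begin{proposition}\label{distance}
For every newform $f$ of level $N$,
\[
\|\Theta_f-\theta\|^2=(b_f,b_f)+\sum_v\cE_v(\mu_{f,v}-\nu_v)=\frac{2I_f}{\psi(N)} .
\]
In particular $\kappa:=\max_{f\in\cB_N}\|\Theta_f-\theta\|^2\ll\log N/\psi(N)$.
\end{proposition}

\begin{proof}
The polar divisor of $j$ is supported on the cusps. By the Manin--Drinfeld theorem, $\iota$ maps the cusps to torsion points. Thus $b(\theta)=0$, and the first equality is \eqref{hodge1}.

By \eqref{square} we have $\|\Theta_f-\theta\|^2=2\,\Theta_f\cdot\theta$. Apply \eqref{induction} to the section of $j^*\mathcal O(1)$ whose norm is $1/\max(1,|j|_v)$. The cusps have height zero for $\Theta_f$, so
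\[
\psi(N)\,\Theta_f\cdot\theta=\sum_v\int\log^+|j|_v\;d\mu_{f,v}.
\]

It remains to see that the finite places contribute nothing. The class $\Theta_1-\Theta_f$ is nef, so \eqref{t1} gives $0\le\mu_{f,v}\le g\mu_v$. Hence $\mu_{f,v}$ is supported on the reduction graph of the stable model. No point of this graph has a neighbourhood isomorphic to an open disc \cite[Chapter 4]{Ber}. On the other hand, by Tate's parametrization, the region $|j|_v>1$ over $\cc_v$ is a disjoint union of open discs, one for each cusp, with a root of the Tate parameter as coordinate. So $|j|_v\le1$ on the support of $\mu_{f,v}$. The bound for $\kappa$ follows from Lemma~\ref{RS}.
\end{proof}

\section{The Hodge index theorem on the square of the curve}\label{sec:sieve}

The next proposition bounds the heights $Q(f,h,k)$ by intersection numbers on the curve.

\begin{proposition}\label{bilinear}
Let $f\in\cB_N$.
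\begin{itemize}
\item[(i)] For all real numbers $a_h$, indexed by $h\in\cB_N\setminus\{f\}$,
\[
\Big|\sum_{h,k\ne f}a_ha_k\,Q(f,h,k)\Big|\le4\sum_{h\ne f}a_h^2\;\Theta_f\cdot\Theta_h .
\]
\item[(ii)] For every $h\in\cB_N$ we have $Q(f,f,h)=2(\pi_hb_f,b_f)\ge0$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $S=p_1^*\Theta_f+p_2^*\Theta_f$ and $T=\sum_{h\ne f}a_h\pi_h$.

(i) For $\epsilon>0$, the two classes $M=(1+\epsilon)S\pm t_f$ are nef by \eqref{parallel}. The divisors $[t_f]$ and $[t_T]$ have degree zero on the fibres of both projections. Taking $F$ for the class on $X$ in \eqref{rules}, we find $[t_f]^2=-2$ and $[t_f]\cdot[t_T]=0$. Therefore
\[
[M]^2=2(1+\epsilon)^2-2>0,\qquad[t_T]\cdot[M]=0 .
\]
By \eqref{hodge2} and \eqref{rules},
\[
0\ge t_T^2\cdot M=-4(1+\epsilon)\,\Theta_f\cdot\Theta_{T^2}\pm t_f\cdot t_T^2 .
\]
Let $\epsilon\to0$, and use $T^2=\sum a_h^2\pi_h$ and \eqref{zhang}.

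(ii) We apply Lemma~\ref{zero} to $X^2\subset J^2$ and to the pull-backs of $L_f$ by the two projections, their sum and their difference. For a surface the conclusion is linear in $H$, so it holds for every canonical class $H$. In particular
\[
(S\pm t_f)^2\cdot t_h=0,\qquad(p_i^*\Theta_f)^2\cdot t_h=0 .
\]
Adding the equations for the two signs and using \eqref{rules}, we get
\[
t_f^2\cdot t_h=-S^2\cdot t_h=-2\,p_1^*\Theta_f\cdot p_2^*\Theta_f\cdot t_h=2(\pi_hb_f,b_f).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sieve}]
We must bound the operator norm of the real symmetric matrix $(Q(f,h,k))_{h,k}$. By \eqref{square} and the triangle inequality,
\[
2\,\Theta_f\cdot\Theta_h=\|\Theta_f-\Theta_h\|^2\le\big(\|\Theta_f-\theta\|+\|\Theta_h-\theta\|\big)^2\le4\kappa .
\]
By Proposition~\ref{bilinear}(i), the block with $h,k\ne f$ has norm at most $8\kappa$. By part (ii) and Proposition~\ref{distance}, the remaining row satisfies
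\begin{equation}\label{row}
\sum_h|Q(f,f,h)|\le2(b_f,b_f)\le2\kappa ,
\end{equation}
and so does the remaining column. The norm is thus at most $12\kappa\ll\log N/\psi(N)$.
\end{proof}

\section{Local contributions at prime level}\label{sec:local}

Let $N=p$ be a large prime. Then $\cB_p$ is an orthonormal basis of the cusp forms of weight two, $\sum_f\pi_f=1$, and $g=p/12+O(1)$. Put
\[
\varphi_v(f)=-\int G_v\;c_1(t_f)c_1(t_1).
\]
If $v\ne p,\infty$, then $X$ has a smooth model which is finite over the $j$-line. In that case $\mu_{f,v}=\mu_v=\nu_v$ is the Dirac measure at the point given by the special fibre, and $\varphi_v(f)=0$. We treat the two other places in turn. All estimates are uniform in $f$.

\subsection{The infinite place}

\begin{lemma}\label{arch}
We have $\varphi_\infty(f)=O(1)$ and $\cE_\infty(\mu_\infty-\nu_\infty)=O(1/p)$.
\end{lemma}

\begin{proof}
Let $\muhyp=y^{-2}dx\,dy$ and $B=y^2\sum_h|h|^2$, so that $\mu_\infty=g^{-1}B\muhyp$. We use two known facts. First, $B=O(1)$ uniformly in $p$ \cite{JK}. Second, the spectrum of the Laplacian on functions of mean zero is at least $3/16$ \cite{Se}. Since $\cE_\infty$ is dual to the Dirichlet form, the second fact gives
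\begin{equation}\label{gap}
\cE_\infty(u\,\muhyp)\ll\int|u|^2\,d\muhyp\qquad\text{if }\int u\,d\muhyp=0 .
\end{equation}

Put $\alpha_h=h(z)\,dz$ and $\eta_{fh}=\frac i2\alpha_f\wedge\overline{\alpha}_h=y^2f\overline h\,\muhyp$. By \eqref{parallel},
\[
c_1(t_h)=-\tfrac i2\big(p_1^*\alpha_h\wedge p_2^*\overline\alpha_h+p_2^*\alpha_h\wedge p_1^*\overline\alpha_h\big).
\]
Hence $c_1(t_f)c_1(t_h)=-2\Re(\eta_{fh}\otimes\overline{\eta}_{fh})$. The normalization of $G_\infty$ and \eqref{gap} give
\[
\varphi_\infty(f)=2\sum_h\cE_\infty(\eta_{fh}-\delta_{fh}\mu_\infty)\ll\int B\,d\mu_{f,\infty}+\frac1g\int B\,d\mu_\infty\ll1 .
\]

Let $\mu_0$ be $\muhyp$ scaled to total mass one. By \eqref{gap} we have $\cE_\infty(\mu_\infty-\mu_0)\ll1/p$. The measure $\nu_\infty-\mu_0$ has the potential
\[
\frac{1}{p+1}\big(\log^+|j|+6\log(y|\eta|^4)\big).
\]
The function in brackets comes from $X_0(1)$, where it has finite Dirichlet integral. So $\cE_\infty(\nu_\infty-\mu_0)\ll1/p$, and the triangle inequality finishes the proof.
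\end{proof}

\subsection{The special fibre at $p$}
By Deligne and Rapoport \cite{DR}, the reduction graph $\Gamma$ has two vertices $P_0,P_1$ of genus zero, joined by $g+1$ edges. We index the edges by $r$ and orient them from $P_0$ to $P_1$. Their lengths $\ell_r$ lie in $\{1,2,3\}$, and at most two exceed $1$. By Eichler's mass formula, the effective resistance between the vertices is
\[
\varrho=\Big(\sum_r\ell_r^{-1}\Big)^{-1}=\frac{12}{p-1}.
\]
The map $j$ has degrees $1$ and $p$ on the two components, so $\nu_p=(\delta_{P_0}+p\,\delta_{P_1})/(p+1)$.

The space $H_1(\Gamma,\rr)$ consists of the vectors $(\beta_r)$ with sum zero. The monodromy pairing is $\sum\ell_r\beta_r\beta'_r$, and $\TT$ acts faithfully by self-adjoint operators. So each $\pi_h$ is the orthogonal projection onto a unit vector $\beta_h$, and these vectors form an orthonormal basis. The normal to $H_1(\Gamma,\rr)$ is $(\ell_r^{-1})$, whence
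\begin{equation}\label{kernel}
\ell_r\sum_h\beta_{h,r}^2=1-\varrho/\ell_r .
\end{equation}
Let $\eta_{fh,p}$ be the measure on $\Gamma$ with constant density $\beta_{f,r}\beta_{h,r}$ on the edge $r$.

The Jacobian is totally degenerate at $p$. In this situation Gubler's theorem \cite[Theorem 6.7]{Gu} describes the measure of $n$ canonical classes on an $n$-dimensional subvariety. It is carried by the $n$-dimensional cells of the skeleton, and its density is $n!$ times the mixed discriminant of the associated bilinear forms. On the edge $r$, the form of $\Theta_f$ is $\beta_{f,r}^2$. On the cell $r\times r'$, the form of $t_h$ has zero diagonal and off-diagonal entries $-\beta_{h,r}\beta_{h,r'}$. Therefore
\begin{equation}\label{tropical}
\mu_{f,p}=\eta_{ff,p},\qquad c_1(t_f)c_1(t_h)=-2\,\eta_{fh,p}\otimes\eta_{fh,p}.
\end{equation}

\begin{lemma}\label{padic}
We have
\[
\varphi_p(f)=\Big(\frac16+o(1)\Big)\log p,\qquad
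\cE_p(\mu_{f,p}-\mu_p)-\cE_p(\mu_{f,p}-\nu_p)=-\Big(\frac13+o(1)\Big)\frac{\log p}{g}.
\]
\end{lemma}

\begin{proof}
Let $\sigma_r$ be the uniform probability measure on the edge $r$, minus $\frac12(\delta_{P_0}+\delta_{P_1})$. Its potential is $x(\ell_r-x)/(2\ell_r)$ on that edge and zero elsewhere. So the $\sigma_r$ and $\delta_{P_0}-\delta_{P_1}$ are pairwise orthogonal for $\cE_p$, with
\[
\cE_p(\sigma_r)=\frac{\ell_r}{12}\log p,\qquad\cE_p(\delta_{P_0}-\delta_{P_1})=\varrho\log p .
\]
The measure $\mu_{f,p}$ gives the edge $r$ the mass $m_r=\ell_r\beta_{f,r}^2$. By \eqref{kernel}, $\mu_p=g^{-1}\sum_h\mu_{h,p}$ gives it the mass $m'_r=(1-\varrho/\ell_r)/g$. With $c=\frac12-\frac1{p+1}$ we have
\begin{equation}\label{expand}
\mu_{f,p}-\mu_p=\sum_r(m_r-m'_r)\sigma_r,\qquad\mu_{f,p}-\nu_p=\sum_rm_r\sigma_r+c(\delta_{P_0}-\delta_{P_1}).
\end{equation}

Proposition~\ref{distance} now gives $\sum m_r^2\ll1/p$. In particular the edges of length greater than one carry mass $o(1)$, and
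\begin{equation}\label{masses}
\sum_rm_r(\ell_r-\varrho)=1+o(1),\qquad\sum_rm'_r(\ell_r-\varrho)=1+o(1).
\end{equation}
Note that $\ell_rm_r'=(\ell_r-\varrho)/g$. By \eqref{expand}, the difference of the two energies, divided by $\log p$, is
\[
-\frac16\sum_r\ell_rm_rm'_r+\frac1{12}\sum_r\ell_r{m'_r}^2-c^2\varrho=\frac1g\Big(-\frac16+\frac1{12}-\frac14+o(1)\Big).
\]
This is the second formula.

For the first, \eqref{tropical} gives $\varphi_p(f)=2\sum_h\cE_p(\eta_{fh,p}-\delta_{fh}\mu_p)$. Moreover
\[
\eta_{fh,p}-\delta_{fh}\mu_p=\sum_r(\ell_r\beta_{f,r}\beta_{h,r}-\delta_{fh}m'_r)\sigma_r .
\]
Using \eqref{kernel} and \eqref{masses}, we obtain
\[
\frac{\varphi_p(f)}{\log p}=\frac16\sum_r\ell_r^3\beta_{f,r}^2\sum_h\beta_{h,r}^2+O(1/p)=\frac16\sum_rm_r(\ell_r-\varrho)+O(1/p)=\frac16+o(1).\qedhere
\]
\end{proof}

\section{Isotypic part of the self-intersection}\label{sec:final}

We keep the notation of Section~\ref{sec:local}. By \eqref{zhang}, the sum in Theorem~\ref{asymp} is $t_f\cdot t_1^2$. The following identity refines Zhang's formula for the height of $\Delta$.

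\begin{lemma}\label{identity}
We have
\[
t_f\cdot t_1^2=\frac{\omega_a^2}{2g-2}+(2g-2)\|\Theta_f-\xi\|^2+4\|\Theta_f-e\|^2-\sum_v\varphi_v(f).
\]
\end{lemma}

\begin{proof}
Expand one factor $t_1$ by \eqref{t1}. By \eqref{rules},
\[
t_f\cdot t_1^2=t_f\cdot t_1\cdot\cD+4\,\Theta_f\cdot e-2e^2 .
\]
Next apply \eqref{induction} to the canonical section of $\cD$, and use \eqref{t1} again:
\[
t_f\cdot t_1\cdot\cD=4\,\Theta_f\cdot\Theta_1-\sum_v\varphi_v(f)=2\,\Theta_f\cdot\omega_a+4\,\Theta_f\cdot e-2e^2-\sum_v\varphi_v(f).
\]
By \eqref{square} we have $2\,\Theta_f\cdot e-e^2=\|\Theta_f-e\|^2$ and $2\,\Theta_f\cdot\xi=\|\Theta_f-\xi\|^2+\xi^2$. Substituting these proves the lemma.
\end{proof}

We take two facts about $X_0(p)$ from Abbes--Ullmo \cite{AU} and Michel--Ullmo \cite{MU}:
\begin{equation}\label{known}
\omega_a^2=\Big(\frac83+o(1)\Big)g\log p,\qquad(b(\xi),b(\xi))\ll\frac{\log p}{p^2}.
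\end{equation}
The first is their formula $(3+o(1))g\log p$ for the minimal regular model, less the correction $(\frac13+o(1))g\log p$ from the graph $\Gamma$. The second is the bound $O(\log p)$ for the N\'eron--Tate height of $K_X-(2g-2)\infty$; see \cite[Section 6]{MU}.

\begin{proof}[Proof of Theorem~\ref{asymp}]
By \eqref{known} and Lemmas~\ref{arch}, \ref{padic} and~\ref{identity},
\begin{equation}\label{almost}
t_f\cdot t_1^2=\Big(\frac43-\frac16+o(1)\Big)\log p+(2g-2)\|\Theta_f-\xi\|^2+4\|\Theta_f-e\|^2 .
\end{equation}
The last two terms are non-negative, which proves the lower bound.

For the asymptotic formula, we compare $\|\Theta_f-\xi\|^2$ with $\|\Theta_f-\theta\|^2$ term by term in \eqref{hodge1}. Each term of the latter is $O(\log p/p)$, by Proposition~\ref{distance}. By \eqref{known} and the Cauchy--Schwarz inequality, the N\'eron--Tate terms differ by $O(p^{-3/2}\log p)$. In the same way, by Lemma~\ref{arch}, the terms at infinity differ by $O(p^{-1}\sqrt{\log p})$. The difference at $p$ is given by Lemma~\ref{padic}, and there are no other terms. Hence
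\[
\|\Theta_f-\xi\|^2=\frac{2I_f}{p+1}-\Big(\frac13+o(1)\Big)\frac{\log p}{g}.
\]
Since $2g-2=p/6+O(1)$, Lemma~\ref{RS} yields
\[
(2g-2)\|\Theta_f-\xi\|^2=\frac43\log p+2\,\frac{L'}{L}(1,\Sym^2f)+o(\log p).
\]
Finally $\xi-e$ is flat, so $\|\xi-e\|^2=(b(\xi),b(\xi))$, and therefore $\|\Theta_f-e\|^2\ll\log p/p$. Inserting these estimates in \eqref{almost} gives the theorem, as $\frac76+\frac43=\frac52$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{rank}]
By Theorem~\ref{asymp}, the sum of $Q(f,h,k)$ over all triples is $\gg p\log p$. By \eqref{row}, the triples with a repeated form contribute at most $6g\kappa\ll\log p$. By Theorem~\ref{sieve}, each term is $O(\log p/p)$. So $\gg p^2$ triples of distinct forms have positive height.

The algebra $\TT^{\otimes3}$ is a product of fields. Its primitive idempotents $\varepsilon$ correspond to the Galois orbits of ordered triples of newforms, and the degree of the field is the size of the orbit. If $\varepsilon\Delta$ is non-zero modulo algebraic equivalence, with rational coefficients, its translates span a space whose dimension is that degree. It is therefore enough to consider an orbit of triples of distinct forms with $\varepsilon\Delta$ algebraically trivial, and to show that $Q$ vanishes on it.

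In that case $\varepsilon\Delta=Z_*D$, where $D$ is a divisor of degree zero on a smooth projective curve $C$ over a number field and $Z$ is a correspondence from $C$ to $X^3$. Let $\tau\in\varepsilon\TT^{\otimes3}$. By the adjunction property of the height pairing \cite[4.0.3]{Bei},
\[
\langle\Delta,\tau\Delta\rangle=\langle\varepsilon\Delta,\tau\Delta\rangle=\langle D,Z^*\tau\Delta\rangle .
\]

Let $V_f=\pi_fH^1(X(\cc),\rr)$. We have $\operatorname{End}(J_\cc)\otimes\qq=\TT$ by Ribet \cite{Ri}, and so the Hodge group of $J$ over $\rr$ is $\prod_f\SL(V_f)$ by Hazama \cite{Ha}. For distinct $f,h,k$, the space $V_f\otimes V_h\otimes V_k$ is thus irreducible under this group, and it has a non-zero part of type $(3,0)$. The kernel of $Z^*\tau:\varepsilon H^3(X^3)\to H^1(C)(-1)$ is a Hodge substructure which contains all classes of type $(3,0)$. So it is the whole space.

By functoriality of the Abel--Jacobi map, the divisor class $Z^*\tau\Delta$ is torsion, and $\langle\Delta,\tau\Delta\rangle=0$. This extends by linearity to real $\tau$. Taking $\tau=\pi_f\otimes\pi_h\otimes\pi_k$ gives $Q(f,h,k)=0$ on the orbit.
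\end{proof}

\end{document}
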